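# Fast periodic management arrests collapse for the two-dimensional cubic Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing cubic Schrödinger equation on $\mathbb R^2$ with a dispersion or nonlinearity coefficient that oscillates in time with a short period $\varepsilon$. Known averaging theorems end at the blowup time of the averaged equation. We prove that for masses up to a fixed amount above that of the ground state, the managed equation does not follow this blowup. For every nonconstant modulation and every such $L^2$ datum, the solution is global once $\varepsilon$ is small. A pulse with mass excess at most $\delta$ never becomes narrower than a constant times $\varepsilon^{1/2}\delta^{-1/4}$. At the ground state mass, the solution scatters. This proves, near the threshold, the arrest of collapse predicted in the physics literature in 2002–2003.

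## 1. Introduction

We study

$$
i\partial_tu+\gamma(t/\varepsilon)\Delta u+\mu(t/\varepsilon)|u|^2u=0,\qquad u(0)=\varphi\in L^2(\mathbb R^2).\tag{1.1}
$$

The coefficients $\gamma,\mu$ are real, bounded, measurable and $1$-periodic, with mean $1$. We assume one of the following.

* **(DM) Dispersion management.** Here $\mu\equiv1$, $\gamma$ is not a.e. constant, $1/\gamma$ is bounded, and $[0,1]$ is a finite union of intervals on which $\gamma$ has constant sign.
* **(NM) Nonlinearity management.** Here $\gamma\equiv1$ and $\mu$ is not a.e. constant.

The oscillating coefficient may change sign, and its amplitude is arbitrary. Up to conjugation and rescaling, (DM) includes the equation of Campos, Murphy and Van Hoose [5] for every nonconstant admissible map whose average is focusing. The averaged equation is

$$
i\partial_tu+\Delta u+|u|^2u=0.\tag{NLS}
$$

Write $\|f\|$ for the $L^2$ norm and $M(f)=\|f\|^2$ for the mass. Let $Q$ be the positive radial ground state, $\Delta Q-Q+Q^3=0$. Solutions of (NLS) with $M<M(Q)$ scatter [9]. Every neighborhood of $Q$ contains data that blow up in finite time, for instance $(1+a)Q$ with $a>0$ [12]. The blowup dynamics slightly above $M(Q)$ are the subject of the Merle–Raphaël theory [16].

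### Previous results

**Averaging.** Solutions of (1.1) converge to those of (NLS) on compact subintervals of the averaged lifespan. This is due to Cazenave and Scialom [6] for (NM), and to Antonelli, Saut and Sparber [4] for (DM). The convergence is global when the averaged solution obeys global space-time bounds [6, 5], hence when $M<M(Q)$. See also Murphy [17]. These theorems give no information after the averaged solution blows up.

**Layer-by-layer results.** For piecewise constant coefficients, one can apply the theory of (NLS) on each layer; see [4, 15]. This gives global existence for $M<m_*M(Q)$, where $m_*$ is the least positive value of $\gamma/\mu$. For every $\varepsilon$ there are blowup solutions of mass $m_*M(Q)$. One has $m_*<1$ in case (NM), and in case (DM) with $\gamma>0$.

**Arrest of collapse.** It was predicted that periodic modulation can prevent collapse, by the mechanism of Kapitza's pendulum. For (NM) this is due to Towers and Malomed [21], Saito and Ueda [19], and Abdullaev, Caputo, Kraenkel and Malomed [2]. For (DM) it is due to Abdullaev, Baizakov and Salerno [1]. The evidence, including recent work such as [3], consists of finite-dimensional approximations, formal averaging and numerics.

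Rigorous stabilization results concern autonomous effective models [23, 13]. Kevrekidis, Pelinovsky and Stefanov [13] proved an a priori bound for such a model and stated the problem for the full equation as open. They also showed that the truncated model is unreliable for modulations of bounded amplitude, which is the regime (1.1), and they observed collapse numerically for some data.

### The result

Let $\mathcal G$ be the group of unitary maps

$$
gf(x)=\lambda^{-1}e^{i\theta+i\xi\cdot x}f\big((x-x_0)/\lambda\big),
$$

and write $\lambda(g)=\lambda>0$ for the scale of $g$.

**Theorem 1.** *Assume (DM) or (NM), and fix $\sigma>0$. There are $\delta_0>0$ and $C<\infty$, depending only on $\gamma,\mu,\sigma$, with the following property.*

*Let $0<\delta\le\delta_0$, and let $\mathcal K\subset L^2(\mathbb R^2)$ be a compact set on which $M\le M(Q)+\delta$. Then there is $\varepsilon_0>0$ such that for all $\varphi\in\mathcal K$ and $0<\varepsilon\le\varepsilon_0$, the solution $u^\varepsilon$ of (1.1) satisfies the following.*

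**(a) No blowup.** *The solution is global, and for every bounded interval $I$,*

$$
\int_I\int_{\mathbb R^2}|u^\varepsilon|^4\,dx\,dt\le C\Big(1+\frac{\sqrt\delta}{\varepsilon}|I|\Big).
$$

*If $\varphi\in H^1$, then $u^\varepsilon\in C(\mathbb R;H^1)$.*

**(b) Minimal width.** *There is an interval $J\subset[0,\infty)$, possibly empty or unbounded, such that $\int_{[0,\infty)\setminus J}\int|u^\varepsilon|^4\le C$. For every $t\in J$ there is $g\in\mathcal G$ with*

$$
\|u^\varepsilon(t)-gQ\|\le\sigma,\qquad \lambda(g)\ge C^{-1}\varepsilon^{1/2}\delta^{-1/4}.
$$

*The same holds for negative times.*

**(c) Scattering at the threshold.** *If $M(\varphi)\le M(Q)$, then $u^\varepsilon\in L^4(\mathbb R\times\mathbb R^2)$, and $u^\varepsilon$ scatters in both time directions.*

No symmetry, decay or regularity is assumed. The theorem applies to $(1+a)Q$ for small $a$, and to all other blowup data for (NLS) in this mass range. To my knowledge, it is the first proof that rapid oscillation of a coefficient prevents a blowup that the layer-by-layer criterion allows.

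By (c), the data of the soliton and of the pseudoconformal blowup solution both lead to scattering. In particular, global-in-time averaging fails at $M=M(Q)$.

**Remarks.**

1. The dependence of $\varepsilon_0$ on the data cannot be removed in general, because of the blowup solutions of mass $m_*M(Q)$.
2. For a two-step sign-changing dispersion map one has $m_*>1$. There, global existence was known [4], and the new statements are the bound in (a), together with (b) and (c).
3. The theorem does not treat large mass. For $M>M(Q)$, it does not decide whether the arrested pulse eventually disperses.

### Idea of the proof

For a pulse of width $\lambda$, the period measured in the pulse's own time is $h=\varepsilon/\lambda^2$. Collapse increases $h$, and second-order averaging produces a repulsion of size $h^2$, as in formal modulation theory [11, 2].

The difficulty is that (1.1) has no conserved energy, and the modulation resonates with frequencies $|\xi|\sim\varepsilon^{-1/2}$. An almost conserved energy would control only a bounded number of periods.

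We use only conservation of mass. Write the solution as $g(Q+f)$ with $f$ small in $L^2$. We construct a bounded functional $\mathcal B(f)$ that measures the focusing rate. Over one unit of the pulse's time, its increment is at most

$$
2\delta-c\big(\|f\|^2+h^2\big).
$$

The full $L^2$ norm of $f$ appears with a favorable sign, so resonant radiation needs no separate control. The inequality can be iterated indefinitely, and it gives $h\lesssim\sqrt\delta$.

The linear part of $\mathcal B$ comes from the virial analysis of Merle and Raphaël [16]. Virial estimates near $Q$ for $L^2$ solutions of (NLS) were developed by Dodson [10].

**Notation.** We write $(f,k)=\operatorname{Re}\int f\bar k$, $f=f_{\mathrm r}+if_{\mathrm i}$ and $F(z)=|z|^2z$. Linearity, derivatives and orthogonality are over $\mathbb R$. We abbreviate $L^p(I\times\mathbb R^2)$ to $L^p(I)$ and set

$$
\|u\|_{S(I)}=\|u\|_{L^\infty(I;L^2)}+\|u\|_{L^4(I)}.
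$$

Constants may depend on $\gamma$ and $\mu$.

## 2. Estimates uniform in the period

For $h>0$ put $\gamma_h=\gamma(\cdot/h)$ and $\mu_h=\mu(\cdot/h)$, and put $\gamma_0=\mu_0=1$. Let $\Gamma_h(t)=\int_0^t\gamma_h$, and consider

$$
i\partial_tv+\gamma_h\Delta v+\mu_hF(v)=0.\tag{$E_h$}
$$

Suppose $v$ solves $(E_h)$ and $g\in\mathcal G$ has parameters $(\theta,\xi,x_0,\lambda)$. Then

$$
g(t)\,v(t/\lambda^2)\quad\text{solves }(E_{\lambda^2h}),\tag{2.1}
$$

where $g(t)$ has parameters $\big(\theta-|\xi|^2\Gamma_{\lambda^2h}(t),\ \xi,\ x_0+2\xi\Gamma_{\lambda^2h}(t),\ \lambda\big)$. This transformation preserves the mass and the space-time $L^4$ norm. Our class of coefficients is invariant under translation and reflection of time.

For every measurable $\Phi\ge0$,

$$
|\Gamma_h(t)-t|\le Ch,\qquad \int\Phi(\Gamma_h(t))\,dt\le C\int\Phi(s)\,ds.\tag{2.2}
$$

By scaling, it suffices to check this for $h=1$. The first bound follows from periodicity. For the second, $\Gamma_1$ is uniformly bi-Lipschitz on the intervals where $\gamma$ has constant sign, and only boundedly many of these meet $\Gamma_1^{-1}(s)\subset[s-C,s+C]$.

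As in [18], (2.2) transfers the free Strichartz estimate to $e^{i\Gamma_h(t)\Delta}$. It also transfers the local smoothing estimate [8]. By duality and the Christ–Kiselev lemma [7], a solution of $i\partial_tw+\gamma_h\Delta w=N$ on $I\ni0$ satisfies

$$
\|w\|_{S(I)}\lesssim\|w(0)\|+\|N\|_{L^{4/3}(I)}.\tag{2.3}
$$

If $I$ is bounded and $\chi\in C_c^\infty$, it also satisfies

$$
\|\chi w\|_{L^2(I;H^{1/2})}\lesssim_{\chi,I}\|w(0)\|+\|N\|_{L^{4/3}(I)}.\tag{2.4}
$$

Both estimates are uniform in $0\le h\le1$.

The usual contraction argument based on (2.3) gives local well-posedness in $L^2$, conservation of mass, and persistence of $H^1$ regularity. A solution with finite $L^4$ norm on its forward lifespan is forward global. It also scatters, meaning that $e^{-i\Gamma_h(t)\Delta}v(t)$ converges in $L^2$. There is $\eta_0>0$, independent of $h$, such that data of norm at most $\eta_0$ give global solutions with $\|v\|_{S(\mathbb R)}\le1$.

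Define

$$
\mathcal D_h(\varphi,N)(t)=e^{i\Gamma_h(t)\Delta}\Big(\varphi+i\int_0^te^{-i\Gamma_h(s)\Delta}\mu_h(s)N(s)\,ds\Big).
$$

Subdividing into intervals of small $L^4$ norm gives the standard **stability property**, uniformly in $h$. Suppose $\|\tilde v\|_{L^4(I)}\le K$, and suppose $e=\tilde v-\mathcal D_h(\varphi,F(\tilde v))$ is small in $S(I)$ in terms of $K$. Then the solution $v$ with datum $\varphi$ exists on $I$, and $\|v-\tilde v\|_{S(I)}\lesssim_K\|e\|_{S(I)}$.

**Lemma 2.** *Let $I\ni0$ be compact and $h_n\to0$. Suppose $i\partial_tw_n+\gamma_{h_n}\Delta w_n=N_n$, with $\|w_n(0)\|+\|N_n\|_{L^{4/3}(I)}$ bounded. Then a subsequence converges in $L^p(I\times B)$ for every ball $B$ and every $p<4$. Along it, $(w_n(t),\phi)$ converges uniformly in $t$ for every $\phi\in L^2$.*

*Proof.* The sequence is bounded in $S(I)$, and $\partial_tw_n$ is bounded in $L^{4/3}(I;H^{-2})$. The Arzelà–Ascoli theorem gives convergence in $C(I;H^{-2}_{\rm loc})$, and hence the last assertion. Interpolation with (2.4) and (2.3) gives the first. ∎

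Since $\gamma_{h_n},\mu_{h_n}\to1$ weak-$*$ in $L^\infty$, Lemma 2 allows passage to the limit in $(E_{h_n})$.

**Lemma 3.** *Let $v$ solve (NLS) on an interval $I\ni0$, with $v(0)=\varphi$ and $\|v\|_{L^4(I)}<\infty$. Let $h_n\to0$, and let $v_n$ solve $(E_{h_n})$ with datum $\varphi_n$.*

1. *If $\varphi_n\to\varphi$ in $L^2$, then $v_n$ exists on $I$ for large $n$, and $\|v_n-v\|_{S(I)}\to0$.*
2. *If $\varphi_n\rightharpoonup\varphi$ and $\limsup\|\varphi_n-\varphi\|<\eta_0$, then $v_n$ exists on $I$ for large $n$, and $\limsup\|v_n\|_{L^4(I)}<\infty$.*

*Proof.* (1) By stability and (2.3), it suffices to show that $\mathcal D_h(\varphi,N)\to\mathcal D_0(\varphi,N)$ in $S(\mathbb R)$ for each $(\varphi,N)\in L^2\times L^{4/3}$. By (2.3) again, we may take $\varphi$ and $N$ smooth and compactly supported.

Use $|\Gamma_h-t|\le Ch$ and integrate $\mu_h-1$ by parts. This gives convergence in $L^\infty(\mathbb R;H^1)$, both of $\mathcal D_h$ and of the bracket in its definition. Convergence in $L^4$ on bounded intervals follows. The bracket is constant near $t=+\infty$ and near $t=-\infty$. Hence (2.2) makes the $L^4$ norm on $\{|t|>T\}$ small for large $T$, uniformly for small $h$.

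(2) Let $\tilde v_n$ and $r_n$ solve $(E_{h_n})$ with data $\varphi$ and $\varphi_n-\varphi$. Then $\tilde v_n\to v$ in $S(I)$, and $\|r_n\|_{S(\mathbb R)}\le1$.

By Lemma 2, every local limit of $r_n$ solves (NLS) in $L^\infty L^2\cap L^4$ with datum zero. Hence $r_n\to0$ in $L^2_{\rm loc}(\mathbb R^{1+2})$. Approximating $v$ in $L^4$ by bounded functions of compact support gives $\|r_n\tilde v_n\|_{L^2(I)}\to0$. Therefore

$$
\|F(\tilde v_n+r_n)-F(\tilde v_n)-F(r_n)\|_{L^{4/3}(I)}\lesssim\|r_n\tilde v_n\|_{L^2(I)}\big(\|r_n\|_{L^4(I)}+\|\tilde v_n\|_{L^4(I)}\big)\to0 .
$$

Apply stability to $\tilde v_n+r_n$. ∎

## 3. The ground state

Let $\Lambda=1+x\cdot\nabla$, which is skew-symmetric, and let

$$
L_+=-\Delta+1-3Q^2,\qquad L_-=-\Delta+1-Q^2 .
$$

We use the standard identities

$$
L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,\quad L_-(xQ)=-2\nabla Q,\quad L_-(|x|^2Q)=-4\Lambda Q .
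$$

For real Schwartz $y$, integration by parts gives

$$
(L_\pm y,\Lambda y)=(L_\pm y,y)-\|y\|^2+(2\pm1)\int Q\,\Lambda Q\;y^2.\tag{3.1}
$$

Define

$$
b(f)=(f,i\Lambda Q),\qquad V(f)=-\tfrac12(f,i\Lambda f),
$$

$$
H(f)=(L_+f_{\mathrm r},f_{\mathrm r})+(L_-f_{\mathrm i},f_{\mathrm i}),\qquad W(f)=\int Q\,\Lambda Q\,(3f_{\mathrm r}^2+f_{\mathrm i}^2).
$$

Substituting $e^{it}(Q+w)$ into (NLS) and linearizing gives

$$
\partial_tw=\mathcal Lw,\qquad \mathcal Lw=i\big(\Delta-1+F'(Q)\big)w=L_-w_{\mathrm i}-iL_+w_{\mathrm r}.
$$

Along this flow, $(w,Q)$ and $(w,i\partial_jQ)$ are constant, and

$$
\frac d{dt}(w,x_jQ)=-2(w,i\partial_jQ),\qquad \frac d{dt}b(w)=2(w,Q),\qquad \frac d{dt}\|w\|^2=4\int Q^2w_{\mathrm r}w_{\mathrm i}.\tag{3.2}
$$

**Coercivity.** Put

$$
\mathcal O=\{iQ,\ |x|^2Q,\ x_1Q,\ x_2Q,\ i\partial_1Q,\ i\partial_2Q\}.
$$

By Weinstein [22] and Kwong [14], $H(f)\ge0$ for $f\in H^1$ with $f\perp Q$. Moreover $H(f)\ge c_1\|f\|^2$ if also $f\perp\mathcal O$, for some $0<c_1\le1$. Projecting off these Schwartz directions gives, for all $f\in H^1$,

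$$
H(f)\ge-C\|f\|\,|(f,Q)|,\qquad H(f)\ge c_1\|f\|^2-C\|f\|\sum_{\phi\in\mathcal O\cup\{Q\}}|(f,\phi)|.\tag{3.3}
$$

**Modulation.** For $p=(p_1,p_2,p',p'')\in\mathbb R\times\mathbb R\times\mathbb R^2\times\mathbb R^2$, set

$$
T_p=ip_1+p_2\Lambda+p'\cdot\nabla+ip''\cdot x,\qquad g_p=e^{T_p}\in\mathcal G .
$$

Then $\lambda(g_p)=e^{-p_2}$, and $p\mapsto g_p\phi$ is smooth into $L^2$ for Schwartz $\phi$. The map $p\mapsto\big((T_pQ,\phi)\big)_{\phi\in\mathcal O}$ is diagonal and invertible. In particular, $(\Lambda Q,|x|^2Q)=-\|xQ\|^2$.

Apply the implicit function theorem to the equations $(Q+k,g_p\phi)=(Q,\phi)$ for $\phi\in\mathcal O$. It shows that every small $k\in L^2$ admits a decomposition

$$
Q+k=g_p(Q+f),\qquad f\perp\mathcal O,\qquad |p|+\|f\|\lesssim\|k\|.\tag{3.4}
$$

For Schwartz $\phi$, Taylor expansion of $(Q+f,\phi)=(Q+k,g_p\phi)$ gives

$$
(f,\phi)=(k-T_pQ,\phi)+(k-\tfrac12T_pQ,T_p\phi)+O_\phi(\|k\|^3).\tag{3.5}
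$$

Finally, there is $\alpha_*>0$ such that

$$
f\perp\mathcal O,\quad\|f\|\le\alpha_*,\quad Q+f\in\mathcal GQ\quad\Longrightarrow\quad f=0.\tag{3.6}
$$

Indeed, $gQ\rightharpoonup0$ as $g$ leaves compact sets, and only the identity fixes $Q$. So $Q+f=g_pQ$ with $p$ small. Then $f=T_pQ+O(|p|^2)$, and orthogonality forces $p=0$.

## 4. A virial functional that is bounded on $L^2$

The form $V$ is not defined on $L^2$, so we truncate it. For small $\rho>0$, let $P$ be convolution with an even nonnegative smooth mollifier of mass one at scale $\rho$, supported in $\{|x|\le\rho\}$. Fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put

$$
\chi(x)=\chi_0(\rho^2\log\langle x\rangle),\qquad \Pi=\chi P .
$$

Then

$$
\|\Pi f\|\le\|f\|,\qquad\|\nabla Pf\|\lesssim\rho^{-1}\|f\|,\qquad \langle x\rangle(|\nabla\chi|+|\Delta\chi|)\lesssim\rho^2.\tag{4.1}
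$$

For fixed $\rho$, the quadratic form $V(\Pi f)$ is bounded on $L^2$. It is also weakly sequentially continuous, because $\Pi$ is compact and $\Lambda\Pi$ is bounded.

Let $w$ solve $\partial_tw=\mathcal Lw$ with $w(0)\in L^2$ orthogonal to $\mathcal O\cup\{Q\}$. By (3.2), $w(t)$ stays orthogonal to $Q$, $x_jQ$ and $i\partial_jQ$. Hence there is a unique $z\in\operatorname{span}(iQ,\Lambda Q)$ with $w(1)-z\perp\mathcal O$, and $\|z\|\lesssim\|w(0)\|$.

**Lemma 4.** *There are $\rho>0$ and $c_2\in(0,1]$ such that, for all such $w$,*

$$
V\big(\Pi(w(1)-z)\big)-V(\Pi w(0))-\big(w(1)-\tfrac12z,\,i\Lambda z\big)+\int_0^1\big(\|w\|^2-W(w)\big)\,dt\ \ge\ c_2\|w(0)\|^2 .
$$

*Proof.* Normalize $\|w(0)\|=1$, so that $\|w(t)\|\simeq1$ on $[0,1]$. Below, $o(1)$ refers to $\rho\to0$ and is uniform in $w$.

We have

$$
V\big(\Pi(w(1)-z)\big)-V(\Pi w(1))=\big(w(1)-\tfrac12z,\ \Pi^*i\Lambda\Pi z\big).
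$$

Also $\Pi^*i\Lambda\Pi z\to i\Lambda z$ in $L^2$, uniformly for bounded $z\in\operatorname{span}(iQ,\Lambda Q)$. Put $\psi=\Pi w$. Local smoothing (2.4) and the decay of $Q$ give $\int_0^1|W(w)-W(\psi)|\,dt=o(1)$. So the left side of the asserted inequality equals $\mathcal R+o(1)$, where

$$
\mathcal R=V(\psi(1))-V(\psi(0))+\int_0^1\big(\|w\|^2-W(\psi)\big)\,dt .
$$

The function $\psi$ is smooth and compactly supported in $x$. It satisfies $\partial_t\psi=\mathcal L\psi+e$, where

$$
e=i\chi\,[P,F'(Q)]w-2i\nabla\chi\cdot\nabla Pw-i(\Delta\chi)Pw .
$$

Since $|[P,F'(Q)]w|\lesssim\rho\langle x\rangle^{-1}P|w|$, (4.1) gives $\|\langle x\rangle e\|\lesssim\rho$. By (3.1),

$$
\frac d{dt}V(\psi)=-(\mathcal L\psi+e,i\Lambda\psi)=H(\psi)-\|\psi\|^2+W(\psi)+O(\rho\|\psi\|_{H^1}).
$$

Set $\mathcal E(t)=H(\psi)+\|w\|^2-\|\psi\|^2$. Since $\|\psi\|_{H^1}\le\mathcal E+C$, we obtain

$$
\mathcal R\ge(1-C\rho)\int_0^1\mathcal E(t)\,dt-o(1).
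$$

Now $(\psi,Q)=o(1)$, and $|(\psi,\phi)|\le Ct+o(1)$ for $\phi\in\mathcal O$. Because $\|\psi\|\le\|w\|$, the two inequalities in (3.3) give

$$
\mathcal E(t)\ge\max\big(0,\ c_1\|w(t)\|^2-Ct\big)-o(1).
$$

The integral of the maximum over $[0,1]$ has a positive lower bound independent of $w$ and $\rho$. Take $\rho$ small. ∎

Fix this $\rho$ from now on, and define

$$
\mathcal B(f)=b(f)-V(\Pi f).
$$

## 5. The repulsion produced by the modulation

Let $\beta$ be the periodic function of mean zero with $\beta'=\gamma-1$ in case (DM), and $\beta'=\mu-1$ in case (NM). Put

$$
\kappa=\int_0^1\beta^2>0,\qquad \kappa_*=12\,\kappa\int Q^4|\nabla Q|^2>0 .
$$

The function $\beta$ vanishes at some point $s_0$. **In Sections 5–7 we translate the coefficients so that $\beta(0)=0$.**

Let $Q_h$ solve $(E_h)$ with datum $Q$, so that $Q_0=e^{it}Q$. Let $\zeta_h$ solve the linearized equation

$$
\partial_t\zeta_h=i\gamma_h\Delta\zeta_h+i\mu_hF'(Q_h)\zeta_h\tag{5.1}
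$$

with a fixed Schwartz datum.

**Lemma 5.** *For small $h$ these solutions exist on $[0,2]$, and*

$$
\|Q_h(t)-Q_0(t)\|_{H^2}+\|\zeta_h(t)-\zeta_0(t)\|_{H^2}\lesssim h .
$$

*At times $\tau\in h\mathbb Z\cap[0,2]$ the bound improves to $O(h^2)$, and*

$$
b\big(e^{-i\tau}Q_h(\tau)\big)=-\kappa_*\tau h^2+O(h^3).\tag{5.2}
$$

*Proof.* **The expansion.** The pair $U=(Q_h,\zeta_h)$ solves a system

$$
\partial_tU=X(U)+\beta'(t/h)\,Y(U).
$$

Here $X$ is the vector field with $\gamma=\mu=1$. The field $Y$ is its linear part in case (DM), and its cubic part in case (NM).

We seek an approximate solution $U_0(t)+\sum_{j=1}^3h^jU_j(t,t/h)$, where $U_0=(Q_0,\zeta_0)$ and each $U_j(t,s)$ is $1$-periodic in $s$. All fields below are evaluated at $U_0(t)$. Let $Z=X'Y-Y'X$, and let $\beta_1$ be the periodic primitive of $\beta$ with mean zero. The equations at orders $1$ and $h$ are solved by

$$
U_1=\beta Y,\qquad U_2=\beta_1Z+\tfrac12(\beta^2-\kappa)Y'Y+U_*(t),
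$$

where $U_*$ is still free. At order $h^2$ the equation is

$$
\partial_tU_2+\partial_sU_3=(X'+\beta'Y')U_2+\tfrac12\beta^2(X''+\beta'Y'')[Y,Y].\tag{5.3}
$$

We have $\int_0^1\beta'\beta_1=-\kappa$ and $\int_0^1\beta'\beta^2=0$. Hence (5.3) has a periodic solution $U_3$ precisely when

$$
\partial_tU_*=X'U_*+\kappa\big(\tfrac12X''[Y,Y]-Y'Z\big).\tag{5.4}
$$

Solve this linear Schrödinger system with $U_*(0)=\frac\kappa2Y'Y-\beta_1(0)Z$, so that $U_2(0,0)=0$. Then define $U_3$ by (5.3) and $U_3(t,0)=0$.

The profiles are smooth in $t$ and Lipschitz in $s$, with values in every $H^m$. The approximate solution has the correct datum, and its residual is $O(h^3)$ in $L^\infty([0,2];H^2)$. The linear propagator is unitary on the algebra $H^2$. Gronwall's inequality therefore shows that $U$ exists on $[0,2]$ and differs from the approximation by $O(h^3)$ in $H^2$. Since $U_1(t,0)=0$, both norm bounds follow.

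**The sign.** We now consider only first components. Write the first component of $U_*$ as $e^{it}R(t)$. By phase invariance, for $\tau\in h\mathbb Z$,

$$
e^{-i\tau}Q_h(\tau)=Q+h^2\big(R(\tau)-R(0)\big)+O(h^3).\tag{5.5}
$$

At $Q$ we have $X=iQ$ and $Y=iy$. On real functions, $Y'$ acts as $iK$. Here

$$
y=\Delta Q=Q-Q^3,\quad K=\Delta\quad\text{in case (DM)};\qquad y=Q^3,\quad K=3Q^2\quad\text{in case (NM)}.
$$

In both cases, direct calculation gives

$$
Z=L_-y,\qquad \tfrac12X''[Y,Y]=iQy^2,\qquad (Y'Y,Q)=-\|y\|^2,\qquad K\Lambda Q=(\Lambda+2)y .
$$

Thus (5.4) becomes

$$
\partial_tR=\mathcal LR+i\kappa\,(Qy^2-KL_-y).
$$

The source is purely imaginary, so $(R,Q)$ is constant and equals $-\frac\kappa2\|y\|^2$. By (3.2) and then (3.1),

$$
\frac d{dt}b(R)=\kappa\Big(-\|y\|^2+\int Q\,\Lambda Q\;y^2-\big(L_-y,(\Lambda+2)y\big)\Big)=-3\kappa\,(L_-y,y).
$$

Since $L_-Q=0$,

$$
(L_-y,y)=(L_-Q^3,Q^3)=\int Q^2|\nabla(Q^2)|^2=4\int Q^4|\nabla Q|^2 .
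$$

Together with (5.5) and $b(Q)=0$, this proves (5.2). ∎

## 6. The one-step inequality

Put $a=4/\|xQ\|^2$ and $m_+=\max(m,0)$.

**Proposition 6.** *There are $\alpha_0,c_0>0$ and $C_0\ge1$ with the following property. Let $0<h\le\alpha_0$, and let $f\perp\mathcal O$ with $\|f\|\le\alpha_0$. Set*

$$
m=M(Q+f)-M(Q),\qquad D=\|f\|^2+h^2+|m|,\qquad \tau=h\lceil1/h\rceil .
$$

*Then the solution $v$ of $(E_h)$ with datum $Q+f$ exists on $[0,2]$. We can write $v(\tau)=g(Q+f^+)$, with $g\in\mathcal G$ and $f^+\perp\mathcal O$, so that*

$$
\|v-e^{it}Q\|_{S([0,2])}+\|f^+\|\le C_0(\|f\|+h),\tag{6.1}
$$

$$
|\log\lambda(g)+a\,\mathcal B(f)|\le C_0D,\tag{6.2}
$$

$$
\mathcal B(f^+)\le\mathcal B(f)-c_0D+2m_+.\tag{6.3}
$$

*Proof.* By Lemma 5 and stability, $v$ exists on $[0,2]$, and $r=v-Q_h$ satisfies $\|r\|_{S([0,2])}\lesssim\|f\|$. Put

$$
k=e^{-i\tau}v(\tau)-Q=e^{-i\tau}r(\tau)+O_{L^2}(h^2).
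$$

Decompose $Q+k=g_p(Q+f^+)$ by (3.4), and let $g=e^{i\tau}g_p$. This gives (6.1). We also record that $\tau=1+O(h)$ and

$$
2(f,Q)=m-\|f\|^2=O(D).\tag{6.4}
$$

**Step 1: testing against linearized solutions.** Let $N=F(Q_h+r)-F(Q_h)-F'(Q_h)r$. The operator $\gamma_h\Delta+\mu_hF'(Q_h)$ is symmetric. Therefore a solution of (5.1) satisfies the exact identity

$$
\frac d{dt}(r,i\zeta_h)=\mu_h\,(N,\zeta_h).
$$

This lets us average the smooth function $\zeta_h$ in place of the rough function $r$.

The quadratic part of $F(Q+w)$ is

$$
N_2(w)=Q(3w_{\mathrm r}^2+w_{\mathrm i}^2)+2iQw_{\mathrm r}w_{\mathrm i}.
$$

Write $\zeta_0=e^{it}\omega$, so that $\partial_t\omega=\mathcal L\omega$. Use Lemma 5, the embedding $H^2\subset L^\infty$, and $\|r\|_{L^3([0,2])}\lesssim\|f\|$. Integrating the identity gives

$$
\big(e^{-i\tau}r(\tau),i\omega(\tau)\big)=(f,i\omega(0))+\int_0^\tau\mu_h\big(N_2(e^{-it}r),\omega\big)\,dt+O(D^{3/2}).\tag{6.5}
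$$

Indeed, the errors are $O(h^2\|f\|+h\|f\|^2+\|f\|^3)$. We use (6.5) only for $\omega(0)$ in a bounded subset of $\operatorname{span}(iQ,\Lambda Q,i|x|^2Q)$, so the constants are uniform.

**Step 2: the change of scale.** Take

$$
\omega=i|x|^2Q-4(t-\tau)\Lambda Q-4i(t-\tau)^2Q .
$$

Using (6.4) and $f\perp|x|^2Q$, we get $(k,|x|^2Q)=-4b(f)+O(D)$. On the other hand, (3.5) with $\phi=|x|^2Q$ gives

$$
0=(k,|x|^2Q)+p_2\|xQ\|^2+O(D).
$$

Since $\log\lambda(g)=-p_2$ and $\mathcal B(f)=b(f)+O(D)$, this proves (6.2).

**Step 3: the change of $b$.** Take $\omega=\Lambda Q+2i(t-\tau)Q$. Then (6.5), (6.4) and (5.2) give

$$
b(k)-b(f)=\tau\big(m-\|f\|^2-\kappa_*h^2\big)+\int_0^\tau\mu_h\big(N_2(e^{-it}r),\omega\big)\,dt+O(D^{3/2}).\tag{6.6}
$$

By parity and $(Q,\Lambda Q)=0$, we have $(T_pQ,i\Lambda Q)=0$ for every $p$. So (3.5) gives

$$
b(f^+)-b(k)=\big(k-\tfrac12T_pQ,\ T_p\,i\Lambda Q\big)+O(D^{3/2}).\tag{6.7}
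$$

**Step 4: proof of (6.3).** Set $c_0=\frac12\min(c_2,\kappa_*)$. Suppose that (6.3) fails along a sequence with $h_n\to0$ and $\|f_n\|\to0$. Passing to a subsequence, we may assume

$$
\frac{\|f_n\|^2}{D_n}\to d_1,\qquad \frac{h_n^2}{D_n}\to d_2,\qquad \frac{m_n}{D_n}\to d_3,\qquad d_1+d_2+|d_3|=1 .
$$

We may also assume that the modulation parameters, divided by $\sqrt{D_n}$, converge to some $q\in\mathbb R^6$.

Apply Lemma 2 to $r_n/\sqrt{D_n}$. Since $N_n/\sqrt{D_n}\to0$ in $L^{4/3}([0,2])$, the limit has the form $e^{it}w$ with $\partial_tw=\mathcal Lw$. Moreover

$$
f_n/\sqrt{D_n}\rightharpoonup w(0),\qquad k_n/\sqrt{D_n}\rightharpoonup w(1).
$$

Thus $\|w(0)\|^2\le d_1$ and $w(0)\perp\mathcal O$. By (6.4), also $w(0)\perp Q$.

By (3.5), $f_n^+/\sqrt{D_n}\rightharpoonup w(1)-T_qQ$, and this limit is orthogonal to $\mathcal O$. Therefore $q'=q''=0$, and $T_qQ$ is the element $z$ of Lemma 4. In particular, $T_q$ commutes with $i\Lambda$. So the right side of (6.7), divided by $D_n$, tends to $(w(1)-\frac12z,i\Lambda z)$.

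Next consider the integral in (6.6), divided by $D_n$. We pass to the limit using strong $L^2_{\rm loc}$ convergence, the decay of $Q$, and $\mu_{h_n}\to1$ weak-$*$. By (3.2), the limit is

$$
\int_0^1\Big(W(w)+(t-1)\frac d{dt}\|w\|^2\Big)dt=\|w(0)\|^2-\int_0^1\big(\|w\|^2-W(w)\big)\,dt .
$$

Finally, $V(\Pi\,\cdot)$ is weakly sequentially continuous. Adding these limits and applying Lemma 4, we obtain

$$
\begin{aligned}
\lim_{n\to\infty}\frac{\mathcal B(f_n^+)-\mathcal B(f_n)}{D_n}
&\le d_3-d_1-\kappa_*d_2+(1-c_2)\|w(0)\|^2\\
&\le 2(d_3)_+-|d_3|-c_2d_1-\kappa_*d_2\\
&\le 2(d_3)_+-2c_0 .
\end{aligned}
$$

The failure of (6.3) makes this limit at least $2(d_3)_+-c_0$, which is a contradiction. ∎

We enlarge $C_0$ so that $|\mathcal B(f)|\le C_0\|f\|$ whenever $\|f\|\le1$.

## 7. Entering and leaving a neighborhood of the ground state

We use three published theorems on (NLS) in $L^2(\mathbb R^2)$.

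* **Dodson [9].** Solutions with $M<M(Q)$ are global. For each $M_1<M(Q)$, their $L^4(\mathbb R)$ norms are uniformly bounded on $\{M\le M_1\}$.
* **Dodson [10].** A solution with $M=M(Q)$ and infinite forward $L^4$ norm is, up to symmetries, $e^{it}Q$ or its pseudoconformal transform.
* **Tao, Visan and Zhang [20, Proposition 2.1]**, with the critical mass identified by [9]. Let $u_n$ be solutions with $\limsup M(u_n)=M(Q)$, whose $L^4$ norms before and after $t_n$ both tend to infinity. Then a subsequence of $g_nu_n(t_n)$ converges in $L^2$, for suitable $g_n\in\mathcal G$.

The pseudoconformal solution has finite $L^4$ norm in one time direction. So the first two results imply:

**(R)** *A solution of (NLS) with $M\le M(Q)$ and infinite $L^4$ norm in both time directions takes values in $\mathcal GQ$.*

**Lemma 7 (entrance).** *For every $\alpha_1>0$ there are $\delta_1>0$ and $K_1<\infty$ with the following property. Suppose $u$ solves (NLS) with $M(u)\le M(Q)+\delta_1$, and its $L^4$ norms before and after $t_*$ are both at least $K_1$. Then $\operatorname{dist}_{L^2}(u(t_*),\mathcal GQ)<\alpha_1$.*

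*Proof.* Otherwise, take counterexamples with $\delta_1\to0$ and $K_1\to\infty$. By [9] and [20], a subsequence converges modulo $\mathcal G$. By stability, the limit generates a solution with infinite $L^4$ norm in both directions. The limit has mass $M(Q)$ and lies at distance at least $\alpha_1$ from $\mathcal GQ$. This contradicts (R). ∎

Now fix $\alpha\in(0,\alpha_0]$ so small that

$$
2C_0\alpha<\min\big(1,\ \sigma,\ \eta_0,\ \alpha_*,\ \tfrac12\|Q\|_{L^4(\mathbb R^2)}\big).\tag{7.1}
$$

**Lemma 8 (exit).** *There is $\eta>0$ with the following property. Let $v$ solve $(E_h)$ with datum $Q+f$, where*

$$
0<h\le\eta,\qquad f\perp\mathcal O,\qquad\alpha\le\|f\|\le2C_0\alpha,\qquad M(Q+f)\le M(Q)+\eta .
$$

*Then, on at least one of $[0,\infty)$ and $(-\infty,0]$, the solution exists and has $L^4$ norm at most $1/\eta$.*

*Proof.* Otherwise, take counterexamples with $\eta\to0$ and $f_n\rightharpoonup f$. Then $f\perp\mathcal O$, $M(Q+f)\le M(Q)$, and $\limsup\|f_n-f\|<\eta_0$.

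By Lemma 3(2), the solution of (NLS) with datum $Q+f$ has infinite $L^4$ norm in both directions. By (R) and (3.6), $f=0$. But then

$$
\alpha^2\le\|f_n\|^2=M(Q+f_n)-M(Q)-2(f_n,Q)\le o(1),
$$

which is a contradiction. ∎

## 8. Proof of Theorem 1

By time reversal, it suffices to treat $t\ge0$. By compactness of $\mathcal K$, it suffices to prove the conclusions for all sufficiently late terms of any sequence in which $\varepsilon\to0$ and the data converge in $\mathcal K$. We suppress the sequence index. Let $u$ be the solution of (NLS) with the limiting datum.

The constants $\alpha$ and $\eta$ are already fixed. We will choose $\alpha_1$ small, then take $\delta_1,K_1$ from Lemma 7, and finally choose $\delta_0\le\min(1,\delta_1,\eta)$ small. None of these choices depends on $\mathcal K$ or $\delta$.

### Step 1: entrance

Suppose the forward $L^4$ norm of $u$ is at most $2K_1$. Then Lemma 3(1) gives all the conclusions, with $J=\emptyset$.

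Otherwise, choose $t_*$ with $\|u\|_{L^4([0,t_*])}=K_1$. By Lemma 7, $\|u(t_*)-g_*Q\|<\alpha_1$ for some $g_*\in\mathcal G$.

Let $t_0$ be the first point of $\varepsilon(s_0+\mathbb Z)$ after $t_*$, where $s_0$ is the zero of $\beta$ chosen in Section 5. By Lemma 3(1), $u^\varepsilon$ exists on $[0,t_0]$ with $L^4$ norm at most $K_1+1$, and $u^\varepsilon(t_0)\to u(t_*)$. So (3.4) gives

$$
u^\varepsilon(t_0)=g_0(Q+f_0),\qquad f_0\perp\mathcal O,\qquad\|f_0\|\le C\alpha_1\le\alpha,\qquad\lambda(g_0)\simeq\lambda(g_*).
$$

In particular, $\varepsilon/\lambda(g_0)^2\to0$.

### Step 2: iteration

Suppose that $t_j\in\varepsilon(s_0+\mathbb Z)$ and $u^\varepsilon(t_j)=g_j(Q+f_j)$, with $f_j\perp\mathcal O$. Put

$$
\lambda_j=\lambda(g_j),\qquad h_j=\varepsilon/\lambda_j^2 .
$$

If $\|f_j\|\le\alpha$ and $h_j\le\alpha$, apply Proposition 6 through the symmetry (2.1). This continues the solution to

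$$
t_{j+1}=t_j+\varepsilon\lceil1/h_j\rceil\in\varepsilon(s_0+\mathbb Z)
$$

and defines $g_{j+1}$ and $f_{j+1}$, with $\|f_{j+1}\|\le2C_0\alpha$.

By (6.1) and (7.1), at each time in $[t_j,t_{j+1}]$ the solution is within $\sigma$ of some $gQ$ with $\lambda(g)=\lambda_j$. For the same reason,

$$
c\le\|u^\varepsilon\|_{L^4([t_j,t_{j+1}])}^4\le C.\tag{8.1}
$$

Let $m=M(u^\varepsilon)-M(Q)\le\delta$, which is conserved. Write

$$
B_j=\mathcal B(f_j),\qquad D_j=\|f_j\|^2+h_j^2+|m| .
$$

Then $|B_j|\le C_0\|f_j\|\le C_0$, and

$$
B_{j+1}\le B_j-c_0D_j+2m_+,\qquad \Big|\log\frac{h_{j+1}}{h_j}-2aB_j\Big|\le2C_0D_j .\tag{8.2}
$$

In particular, $h_{j+1}\le Ch_j$.

### Step 3: the collapse stops

We claim that if $h_0$ is small enough in terms of $\delta$, then

$$
h_j\le C_1\sqrt\delta\quad\text{for every index }j\text{ reached}.\tag{8.3}
$$

Here $C_1$ depends only on $Q$ and the constants in Proposition 6.

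Put $A=2/\sqrt{c_0}$. If $B_j\ge C_0A\sqrt\delta$ or $h_j\ge A\sqrt\delta$, then $c_0D_j\ge4\delta$. In that case (8.2) gives

$$
B_{j+1}\le B_j-\tfrac12c_0D_j\le B_j-2\delta.\tag{8.4}
$$

In every case $B_{j+1}\le B_j+2\delta$. Since $B_0\le C_0$, it follows that

$$
B_j\le(C_0A+2)\sqrt\delta\qquad\text{for }j\ge j_0:=\lceil C_0/\delta\rceil .
$$

Take $h_0$ so small that $h_j\le A\sqrt\delta$ for all $j\le j_0$. This is possible because $h_{j+1}\le Ch_j$.

Suppose $h_n>A\sqrt\delta$. Let $\ell$ be the least index such that $h_j>A\sqrt\delta$ for all $\ell\le j\le n$. Then $\ell>j_0$ and $h_\ell\le CA\sqrt\delta$. Inequality (8.4) holds for $\ell\le j<n$, so

$$
\sum_{\ell\le j<n}D_j\le\frac{4C_0}{c_0},\qquad B_j\le(C_0A+2)\sqrt\delta-2\delta(j-\ell).
$$

At most $C\delta^{-1/2}$ of these $B_j$ are positive, and each is at most $C\sqrt\delta$. Hence $\sum_{\ell\le j<n}B_j\le C$. The second inequality in (8.2) now gives $h_n\le Ch_\ell$, which proves (8.3).

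Choose $\delta_0$ so that $C_1\sqrt{\delta_0}\le\min(\alpha,\eta)$. The iteration can then stop only because $\|f_j\|>\alpha$. Also, (8.3) gives

$$
t_{j+1}-t_j\ge\lambda_j^2\ge\frac{\varepsilon}{C_1\sqrt\delta}.\tag{8.5}
$$

### Step 4: global existence

If the iteration never stops, then $t_j\to\infty$ by (8.5). The solution is forward global, and we take $J=[t_0,\infty)$.

Suppose it stops at index $n$, so that $\alpha<\|f_n\|\le2C_0\alpha$. We have

$$
\|f_0\|\le C\alpha_1,\qquad\|f_{j+1}\|\le C_0\big(\|f_j\|+C_1\sqrt{\delta_0}\big).
$$

Choosing $\alpha_1$ and $\delta_0$ small therefore makes $n$ larger than any prescribed number. By (8.1), we can thus ensure that $\|u^\varepsilon\|_{L^4([t_0,t_n])}>1/\eta$.

Apply Lemma 8 at time $t_n$, through (2.1). The backward alternative is excluded. So $u^\varepsilon$ exists on $[t_n,\infty)$, with $L^4$ norm at most $1/\eta$ there. We take $J=[t_0,t_n]$.

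In both cases, (b) follows from Steps 1 and 2 and (8.5). By (8.5), an interval $I$ meets at most $2+C_1\sqrt\delta\,|I|/\varepsilon$ of the intervals $[t_j,t_{j+1}]$. So (8.1) gives the bound in (a). The $H^1$ statement follows from persistence of regularity.

### Step 5: scattering at the threshold

Let $m\le0$, and suppose the iteration never stops. By (8.2), the bounded sequence $B_j$ is decreasing and $\sum_jD_j<\infty$. Hence $\|f_j\|\to0$ and $h_j\to0$.

It follows that $B_j\to0$, and therefore $B_j\ge0$ for all $j$. The second inequality in (8.2) then gives

$$
\log h_n\ge\log h_0-2C_0\sum_{j\ge0}D_j\qquad\text{for all }n .
$$

This contradicts $h_n\to0$. So the iteration stops, and Step 4 gives $u^\varepsilon\in L^4([0,\infty))$. This proves (c) and completes the proof of Theorem 1. ∎
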